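\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\wt}{wt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The Noether line for Gorenstein fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Gorenstein minimal fourfold of general type satisfies $K^4\ge\frac{39}{25}p_g-\frac{244}{25}$, and that this inequality is optimal. Equality occurs precisely for $p_g=250m-4$ with $m\ge2$. We give equations for all fourfolds on this line and show that, for each $m$, their moduli space is irreducible and unirational of dimension $70230m+211$. We also prove that the optimal slope for Gorenstein minimal varieties of even dimension $n\ge4$ is less than $2$ and tends to $\frac43$ as $n$ grows.

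A parity obstruction forces a fourfold of small volume to be fibred in threefolds with $K^3=2$ and $p_g=4$. The slope is then dictated by the worst canonical singularity that such a fibre can have.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
How small can the canonical volume of a variety of general type be, given its geometric genus, and which varieties attain the minimum? For minimal surfaces the answers are Noether's inequality $K^2\ge2p_g-4$ and Horikawa's classification \cite{Hor}.

In dimension three, Kobayashi \cite{Kob} found examples with $K^3=\frac43p_g-\frac{10}3$. The corresponding inequality was proved for smooth minimal threefolds by Catanese, Chen and Zhang \cite{CCZ}, for Gorenstein ones by Chen and Chen \cite{CC}, and in general in \cite{CCJ,CHJ}. Building on \cite{HZ1,CP}, Coughlan, Hu, Pignatelli and Zhang \cite{CHPZ} classified the extremal threefolds with $p_g\ge5$ and described their moduli spaces.

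In dimension $n\ge4$, some inequality $\mathrm{Vol}\ge a_np_g-b_n$ with $a_n>0$ holds by \cite[Corollary 5.1]{CJ}. Explicit bounds when the canonical image has large dimension are given in \cite{Kob,CJL}, and examples of small slope in \cite{CL,ETW}. In this paper we find both the optimal inequality and the extremal varieties for Gorenstein fourfolds.

\subsection{Main theorems}
By a \emph{Gorenstein minimal $n$-fold} we mean a complex projective variety with canonical singularities whose canonical divisor is Cartier, nef and big. This includes all smooth minimal varieties of general type.

\begin{thm}\label{main1}
Every Gorenstein minimal fourfold $X$ satisfies
\begin{equation}\label{Noether}
K_X^4\ge\frac{39}{25}p_g(X)-\frac{244}{25}.
\end{equation}
\end{thm}

To describe the case of equality, let $\FF_m$ be the $\PP(1,1,1,1,2,5)$-bundle over $\PP^1$ with weight matrix
\[
\begin{pmatrix}
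\tau_0&\tau_1&x_1&x_2&x_3&w&y&z\\
1&1&-135m&-83m&-31m&-m&-56m&-140m\\
0&0&1&1&1&1&2&5
\end{pmatrix}.
\]
Consider in $\FF_m$ the complete intersections
\begin{equation}\label{extremal}
x_1x_3=x_2^2,\qquad z^2=y^5+f_4y^3+f_6y^2+f_8y+f_{10},
\end{equation}
where $f_j\in\CC[\tau_0,\tau_1,x_1,x_2,x_3,w]$ has bidegree $(-28mj,j)$.

\begin{thm}\label{main2}
Gorenstein minimal fourfolds with equality in \eqref{Noether} exist exactly for
\[
(p_g,K^4)=(250m-4,\ 390m-16),\qquad m\in\mathbb Z,\ m\ge2.
\]
Their canonical models are precisely the canonical models of those complete intersections \eqref{extremal} which have canonical singularities. For each $m$, the coarse moduli space of these canonical models is irreducible and unirational of dimension $70230m+211$.
\end{thm}

Let $s_n$ be the lower limit of $K_X^n/p_g(X)$ over Gorenstein minimal $n$-folds as $p_g(X)\to\infty$. Thus $s_2=2$ and $s_3=\frac43$, and the two theorems give $s_4=\frac{39}{25}$.

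\begin{thm}\label{main3}
For even $n\ge4$ we have $\frac43\le s_n<2$, and $s_n=\frac43+O(1/n)$.
\end{thm}

The Gorenstein hypothesis cannot be dropped: the products of $X_{28}\subset\PP(1,3,4,5,14)$ with curves have limiting slope $\frac4{15}$. We do not determine the exact value of $s_n$ for even $n\ge6$, nor the optimal slope among smooth minimal fourfolds alone.

\subsection{Idea of the proof}
A \emph{Gorenstein fibration of degree $e$} is a surjective morphism $f\colon X\to B$ with connected fibres onto a smooth projective curve, where $X$ is projective with canonical singularities, $K_X$ is Cartier and $f$-ample, and the general fibre $F$ has $K_F^{\dim F}=e$. Borrowing the word from \cite{CP}, we call $f$ \emph{simple} if $\dim X=4$, $e=2$, $p_g(F)=4$ and $|K_F|$ has a base point. The canonical models of the threefolds $X(2,0;2)$ and $X(2,0;3)$ of \cite{CHPZ} are examples of such $F$.

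The threefolds on the Noether line are fibred in surfaces of volume one. This has no analogue in even dimension, because a Gorenstein minimal variety of odd dimension has even volume. The next possibility is the one that occurs.

\begin{thm}\label{main4}
Let $X$ be a Gorenstein minimal fourfold with $K_X$ ample and $K_X^4<\frac85(p_g(X)-6)$. Then there is a crepant birational morphism $\tilde X\to X$ such that $\tilde X$ admits a simple fibration.
\end{thm}

We show that a simple fibration is birational to a family of genus two curves with a Weierstrass point over a quadric bundle, and so has equations similar to \eqref{extremal}. When the volume is small, many coefficients of the $f_j$ have negative degree and vanish. As in \cite{CP,CHPZ}, the requirement that the singularities be canonical limits how far this can go.

\begin{thm}\label{main5}
Every simple fibration satisfies $K_{X/B}^4\ge\frac{39}{25}\deg f_*\omega_{X/B}$.
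\end{thm}

In the extremal case each fibre has a singular point with leading part
\[
\{z^2=y^5+s^3ty+t^{18}\}\big/\big((s,t)\sim(-s,-t)\big).
\]
The numbers in Theorems \ref{main1} and \ref{main2} all come from its weights $(s,t,y,z)=(67,15,54,135)$.

\subsection{Structure of the paper}
Section \ref{sec:pencil} constructs pencils on varieties of small volume and proves the lower bound in Theorem \ref{main3}. Section \ref{sec:exist} proves Theorem \ref{main4}. Section \ref{sec:eq} finds the equations of simple fibrations, and Section \ref{sec:slope} deduces Theorems \ref{main5} and \ref{main1}. Section \ref{sec:moduli} proves Theorem \ref{main2}. Section \ref{sec:ex} gives the examples which complete Theorem \ref{main3}. The appendix contains an elementary lemma on Newton polygons.

\subsection{Notation and quoted results}
We work over $\CC$ and often omit pullbacks of divisors. Degrees of subvarieties are taken with respect to the canonical divisor of the ambient variety. Canonical singularities are rational, hence Cohen--Macaulay. The canonical model of a Gorenstein minimal variety is again Gorenstein. Besides standard facts from \cite{KM}, we use the following.
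\begin{itemize}
\item[(A)] If the canonical map of an $n$-fold of general type is generically finite, then $\mathrm{Vol}\ge2(p_g-n)$ \cite{Kob}.
\item[(B)] If $L$ is an ample line bundle on an integral projective $n$-fold and $V\subseteq H^0(L)$, then $\dim\Bs V<n+L^n-\dim V$, where $\dim\emptyset=-1$. For $V=H^0(L)$ this is Fujita's $\Delta$-genus inequality \cite[\S4]{Fu1}. Dropping one section raises $\dim\Bs V$ by at most one.
\item[(C)] For a Gorenstein fibration, $f_*\omega_{X/B}$ is nef \cite{Fu2}, so $h^1(B,f_*\omega_X)\le p_g(F)$. The sheaves $R^if_*\omega_X$ are locally free, and the top one is $\omega_B$ \cite{Ko1}.
\item[(D)] An irregular Gorenstein minimal threefold has $K^3\ge\frac43p_g$ \cite[Theorem 1.1]{HZ2}.
\end{itemize}

\section{Pencils of small degree}\label{sec:pencil}

In this section $X$ is a Gorenstein minimal $n$-fold with $n\ge3$ and $L=K_X$ ample. We put $v=L^n$ and $p=p_g(X)$.

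\subsection{The parity obstruction}

\begin{lem}\label{parity}
Let $X\dashrightarrow B$ be a dominant map to a smooth curve with irreducible general fibre. Let $\tilde X$ be the normalized graph, $F$ a general fibre of $\tilde X\to B$, and $e=L^{n-1}F$. If $e^2<v$, then $\tilde X\to X$ is crepant and $\tilde X\to B$ is a Gorenstein fibration of degree $e$. If moreover $n$ is even, then $e$ is even.
\end{lem}

\begin{proof}
The morphism $\tilde X\to X\times B$ is finite. Hence $L$ is ample over $B$, and any exceptional prime divisor $P$ dominates $B$ and has image of codimension two in $X$.

Suppose that $P$ has positive discrepancy. Cut $X$ by $n-2$ general members of a very ample system $|mL|$. The resulting surface has Du Val singularities and meets the image of $P$ in at least $m^{n-2}$ points. Over each of these, $P$ cuts out a curve of positive discrepancy which dominates $B$. So the induced pencil on the minimal resolution has a base point over each of them, and its general member $F'$ has $F'^2\ge m^{n-2}$. The Hodge index theorem gives $(m^{n-2}e)^2\ge m^{n-2}v\cdot m^{n-2}$, a contradiction.

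Thus $\tilde X\to X$ is crepant and $K_F=L|_F$. A general curve section of $F$ by $|mL|$ has canonical degree $m^{n-2}(1+(n-2)m)e$. This is even, and taking $m$ odd proves the last claim.
\end{proof}

\subsection{The canonical image}\label{setting}
Assume now that $n$ is even and $v<2(p-n)$. On a resolution of $X$, let $|M|$ be the moving part of $|L|$, assumed base point free. Let $\Sigma\subset\PP^{p-1}$ be the canonical image, of dimension $k$ and degree $d\ge p-k$, and let $G$ be a general fibre over $\Sigma$. By (A), $k<n$.

Since $L$ and $M$ are nef and $L-M$ is effective, the numbers $d_i=L^{n-i}M^i$ are non-increasing. In particular $v\ge d_k=d\cdot(L^{n-k}G)$, so
\[
L^{n-k}G=1,\qquad p-k\le d\le v<2(p-k).
\]
Hence $G$ is irreducible. As $v\ge2$, Lemma \ref{parity} excludes $k=1$. Let $g$ be the geometric genus of a general curve section of $\Sigma$. The next lemma is classical adjunction theory; compare \cite{R1}.

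\begin{lem}\label{ruling}
We have $p\le d-g+k$. If $d>3g+7$, then $\Sigma$ has a pencil whose general member is irreducible of degree $r\in\{1,2\}$ in $\PP^{p-1}$, with $d\le4g+4$ in the case $r=2$.
\end{lem}

\begin{proof}
Let $H$ be the hyperplane class on a resolution $\Sigma'$ of $\Sigma$. On a general curve section, $h^0(H)\ge p-k+1>\frac d2+1$. So $H$ is non-special there by Clifford's theorem, which gives $p\le d-g+k$ and $d>2g$. A general surface section $S$ therefore has $K_SH<0$ and is birationally ruled.

Assume $d>3g+7$. Contract $(-1)$-curves orthogonal to $H$ as long as possible, and put $A=K_S+H$.

If $A$ is not nef, the cone theorem and $d>4$ show that $S$ is a $\PP^1$-bundle whose fibres have degree $r=1$. Then $h^0(K_S+2H)=d+g-1\ge2$, and $|K_S+2H|$ is composed with the ruling.

If $A$ is nef, then $g\ge1$ and $d=K_S^2+4g-4-A^2$. If $A^2>0$, vanishing gives $0\le\chi(K_S+A)\le A^2-g+2$, whence $d\le3g+7$. So $A^2=0$. We have $h^0(A)=g-q(S)$, and $K_S^2\le8(1-q(S))$ unless $S=\PP^2$. Thus $h^0(A)\le1$ would force $d\le9$, again a contradiction. Therefore $|A|$ is composed with a base point free pencil of curves $R$ with $AR=0$. It follows that $K_SR=-2$, that $r=HR=2$, and that $d\le4g+4$.

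In both cases put $j=3-r$. By Kawamata--Viehweg vanishing, $|K_{\Sigma'}+(k-2+j)H|$ restricts onto $|K_S+jH|$. The tangent plane to $S$ at a general point of $\Sigma'$ is general, so the first system also has one-dimensional image. Its Stein factorization is a pencil which, by Bertini's theorem, cuts out on $S$ the pencil just found.
\end{proof}

When $d>3g+7$, pull this pencil back to $X$, and let $F$ be its general fibre on a resolution. The integers $e_i=L^{n-1-i}M^iF$ satisfy $e_0\ge\dots\ge e_{k-1}=r$.

\begin{lem}\label{hodge}
With $\theta_i=e_i/e_{i-1}$, we have $d\le v\prod_{i=1}^{k-1}\theta_i(2-\theta_i)$. If $r=1$, then $v\ge\frac43d$.
\end{lem}

\begin{proof}
The form $(D,D')\mapsto DD'L^{n-1-i}M^{i-1}$ has at most one positive eigenvalue. The class $F$ is isotropic, is not in the kernel, and is orthogonal to $\theta_iL-M$. So the latter has non-positive square, that is,
\[
d_{i+1}\le2\theta_id_i-\theta_i^2d_{i-1}\le\theta_i(2-\theta_i)d_i.
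\]
Multiplying these proves the first claim. By Lemma \ref{parity}, $e_0\ge2$. So if $r=1$, some $\theta_i$ is at most $\frac12$.
\end{proof}

\begin{prop}\label{lower}
A Gorenstein minimal variety of even dimension $n\ge4$ satisfies $K^n\ge\frac43(p_g-n)-1$.
\end{prop}

\begin{proof}
We may assume that we are in the situation above. If $d\le4g+7$, then $p-n+1\le d-g\le\frac14(3d+7)$, and we conclude by $v\ge d$. Otherwise Lemma \ref{ruling} gives a pencil with $r=1$, and $v\ge\frac43d\ge\frac43(p-k)$.
\end{proof}

\section{Existence of simple fibrations}\label{sec:exist}

\subsection{A fibration of degree two}
Keep the setting of \S\ref{setting}, with $n=4$, so that $k\in\{2,3\}$. We first estimate the contribution of the base locus. A similar use of adjunction on the horizontal fixed component appears in \cite[\S3]{HZ1}.

\begin{lem}\label{extra}
We have $v\ge d+\frac13(2g-2)$.
\end{lem}

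\begin{proof}
Let $Y_0\subset X$ be the moving component of the intersection of $k-1$ general canonical divisors. It maps rationally onto the normalization $T$ of a curve section of $\Sigma$. Let $Y\to T$ be the normalized graph, with general fibre $G$. On $Y$ we have $L=M+E$, where $M\equiv dG$ and $E$ is effective, with support the preimage of $\Bs|L|$. As $L|_G$ is ample of degree one, $E=\Gamma+E'$ with $\Gamma$ a horizontal prime divisor and $E'$ vertical. Put $\ell=L^{4-k}\Gamma$. Then $v\ge L^{5-k}Y\ge d+\ell$. In particular $\ell<d$.

Apply adjunction $k-1$ times. The different is effective \cite[\S4.1]{Ko2}, so the canonical class of the normalization of $Y_0$ is $kL$ minus an effective divisor. By Bertini's theorem this divisor lies over $\Bs|L|$. A divisor contracted by $Y\to Y_0$ is horizontal and lies in $E$. Therefore
\[
K_Y\sim kL-c\Gamma-\Delta,
\]
with $c\in\mathbb Z$ and $\Delta\ge0$ vertical. Now $K_G\sim(k-c)L|_G$, and $G$ is a surface of general type if $k=2$ and a curve of genus at least two if $k=3$. Either way $c\le1$.

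Restrict the relation
\[
K_Y+\Gamma+\Delta+(1-c)E'\sim kL+(1-c)(L-M)
\]
to the normalization of $\Gamma$ and use adjunction again. On a resolution $\Gamma'$ of $\Gamma$ we get
\[
K_{\Gamma'}L^{3-k}\le k\ell+(1-c)(\ell-d)\le k\ell .
\]
If $k=3$, then $\Gamma'\cong T$, and so $2g-2\le3\ell$.

If $k=2$, the same conclusion follows from $(K_{\Gamma'}+L)L\ge2g-2$, which we now check. If the fibres of $\Gamma'\to T$ have positive genus, then $K_{\Gamma'/T}$ is pseudoeffective and the inequality is clear. Otherwise contract $\Gamma'$ to a $\PP^1$-bundle. Since $L$ is nef of degree one on fibres, each contracted curve has degree $0$ or $1$. So $(K+L)L$ does not change, and on the $\PP^1$-bundle it equals $2g-2$.
\end{proof}

\begin{prop}\label{degtwo}
Under the hypotheses of Theorem \ref{main4}, we have $d>3g+7$ and $e_0=2$. The normalized graph of the pencil is crepant over $X$ and is a Gorenstein fibration of degree two.
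\end{prop}

\begin{proof}
The hypothesis implies $v<2(p-4)$, and then $v\ge p-3$ gives $p\ge12$. If $d\le3g+7$, Lemmas \ref{ruling} and \ref{extra} give $d\ge\frac12(3p-16)$ and
\[
v\ge\tfrac19(11d-20)\ge\tfrac16(11p-72)>\tfrac85(p-6).
\]
So $d>3g+7$. If $r=1$, then $v\ge\frac43(p-3)$. If $r=2$, then $v\ge d\ge\frac43(p-4)$ by Lemma \ref{ruling}. In both cases $v>9$, so $e_0\ne1,3$ by Lemma \ref{parity}.

Suppose that $e_0\ge4$, and apply Lemma \ref{hodge}. If $r=1$, then $d/v$ is at most $\frac7{16}$, $\frac9{16}$ or $\frac59$, according as $e_1=1$, $e_1=2$ or $e_1\ge3$. So $v\ge\frac{16}9(p-3)$. If $r=2$, then $d/v$ is at most $\frac34$, $\frac{15}{16}\cdot\frac89=\frac56$ or $\frac34$, according as $e_1=2$, $e_1=3$ or $e_1\ge4$. So $v\ge\frac85(p-4)$. Both bounds contradict the hypothesis. Hence $e_0=2$, and Lemma \ref{parity} applies.
\end{proof}

\subsection{Two lemmas on Gorenstein fibrations}
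The first lemma is a relative version of familiar properties of surfaces with $K^2=1$; for $p_g(G)=2$ compare \cite{CP}.

\begin{lem}\label{degone}
Let $h\colon Y\to T$ be a Gorenstein fibration of degree one with $\dim Y=3$, whose general fibre $G$ has $p_g(G)>0$. Put $\lambda=\deg h_*\omega_{Y/T}$. Then either $p_g(G)=2$ and $K_{Y/T}^3=\frac43\lambda$, or $p_g(G)=1$ and $K_{Y/T}^3=2\lambda$.
\end{lem}

\begin{proof}
Write $K=K_{Y/T}$. The inequalities of Noether and Debarre \cite{De} give $p_g(G)\le2$ and $q(G)=0$. Every fibre is Cohen--Macaulay of degree one, hence integral.

Let $p_g(G)=2$. By (B), the zero scheme $\Gamma$ of the tautological section of $K\otimes h^*(h_*K)^\vee$ meets each fibre in a finite scheme, necessarily of length one. So $\Gamma\cong T$. Its class is $K^2-\lambda KG$, which gives $K\Gamma=K^3-\lambda$. Adjunction gives $3K\Gamma=\lambda$.

Let $p_g(G)=1$. The generator of $h_*K$ cuts on each fibre $G_t$ an integral Gorenstein curve of genus two. Its dualizing sheaf is the restriction of $2K$, and is globally generated. By (C) and base change, $H^1(G_t,K)=0$, so $|2K_{G_t}|$ is base point free. The rank three bundle $h_*(2K)$ commutes with base change, so we get a morphism $Y\to\PP(h_*(2K))$ of degree four. Hence $\deg h_*(2K)=2K^3$. On the other hand, the Riemann--Roch formula $\chi(2K_Y)=\frac12K_Y^3+3\chi(K_Y)$ \cite[\S10]{R2} and (C) give $\deg h_*(2K)=\frac12K^3+3\lambda$.
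\end{proof}

\begin{lem}\label{baselocus}
Let $f\colon X\to B$ be a Gorenstein fibration of degree two with $\dim X=4$ and $p_g(F)\in\{3,4\}$. Let $\fB$ be the base scheme of $f^*f_*\omega_X\to\omega_X$. Then $\dim\fB_b\le4-p_g(F)$ for every $b\in B$.
\end{lem}

\begin{proof}
The fibre $V$ of $f_*\omega_X$ at $b$ embeds in $H^0(X_b,K_X)$. If $X_b$ is integral, apply (B). Otherwise $X_b=Z+Z'$, with $Z$ and $Z'$ prime of degree one. By (B), it suffices to show that the sections in $V$ vanishing on $Z$ form a space of dimension at most one.

If $Z\ne Z'$, then $X_b$ is reduced, connected and Cohen--Macaulay, so $Z\cap Z'$ is a surface. A nonzero section vanishing on $Z$ defines a divisor of degree one on the normalization of $Z'$. This divisor contains a fixed prime divisor over $Z\cap Z'$, so it is unique.

Let $Z=Z'$, and let $\tau$ be a local parameter at $b$. Suppose that a two-dimensional subspace of $V$ vanishes on $Z$, and lift it to a space of sections $\sigma$ of $K_X$ near $X_b$. Each $\sigma\ne0$ vanishes to order exactly one along $Z$. On the normalization of $Z$, the divisor of $\sigma^2/\tau$ has degree two, and it is a fixed divisor plus twice a moving one. So the fixed divisor is zero.

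Where $\sigma^2/\tau$ does not vanish, $\sigma$ is a local equation of $Z$. Thus $Z$ is Cartier outside a set of dimension at most one, with $2$-torsion normal bundle. For large odd $m$, a general curve section of $Z$ by $|mK_X|$ is then an integral Gorenstein curve of canonical degree $m^2(1+2m)$. This number is odd, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main4}}
Replace $X$ by the model $f\colon X\to B$ of Proposition \ref{degtwo}, on which $L=K_X$ is nef. The canonical map of $X$ sends $F$ onto a variety of dimension $k-1$ and degree $r$, with fibres of degree one. If $|K_F|$ were base point free, it would map these fibres birationally onto linear spaces, and $F$ would be uniruled. So $|K_F|$ has a base point, and (B) gives $p_g(F)\le4$. It remains to prove $p_g(F)\ge4$.

\textbf{Case 1}: $k=3$. If $r=2$, then $F$ maps onto a quadric surface and we are done. Let $r=1$, so that $|K_X|$ restricts to a net on $F$. The Hodge index theorem gives $e_1^2\ge e_0e_2=2$. So $e_1=2$, and the net has no fixed divisor. Two general members $S,S'$ meet in a cycle $C+Z$, where $C$ moves, $Z$ is fixed, and both have degree one. In particular $S$ is smooth at the generic point of $Z$. By Bertini's theorem and Serre's criterion, $S$ is a normal Gorenstein surface, with $K_S=2L$.

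On the normalized graph of the pencil $|C|$ on $S$, write $L=C+E$, so that $EC=1$. If this graph were $S$ itself, then $Z=E$ would be a Cartier divisor isomorphic to $\PP^1$ with $Z^2=0$ and $K_SZ=2$. This contradicts adjunction. So there is an exceptional curve, and it is the only horizontal component of $E$. Then $Z$ is vertical of degree one, hence a whole fibre. Thus $L-2C$ is linearly equivalent to an effective divisor, and $h^0(S,L)\ge3$. By (D), $H^1(F,\cO_F)=0$, so $p_g(F)\ge4$.

\textbf{Case 2}: $k=2$. By Lemma \ref{parity} applied to $F$, the normalized graph $\tilde F\to\PP^1$ is crepant over $F$ and is a Gorenstein fibration of degree one. Here $K_{\tilde F/\PP^1}^3=8$. If its general fibre $G$ has $p_g(G)=2$, Lemma \ref{degone} gives $\lambda=6$, and so $p_g(F)\ge4$.

Suppose instead that $p_g(G)=1$. Then $\lambda=4$, $p_g(F)=3$, and the canonical image of $F$ is a conic. We show that $v\ge2p-12$, contrary to the hypothesis.

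Let $S$ be the normalized image of $X$ in $\PP(f_*\omega_X)$, with tautological class $H$ and general fibre $R$ over $B$. Let $\varphi\colon X'\to S$ be the normalized graph. By Lemma \ref{baselocus}, the exceptional locus of $X'\to X$ has fibres of dimension at most two over $B$. So every exceptional divisor dominates $B$, and it is crepant because $\tilde F\to F$ is.

Take a general $T\in|H+NR|$ with $N\gg0$. Then $Y=\varphi^{-1}(T)\to T$ is a Gorenstein fibration of degree one, with $K_{Y/T}=L-K_S$. Since $L-H$ is effective, Lemma \ref{degone} gives
\[
L^3Y-3K_ST\ge2(H-K_S)T.
\]
As $L^3Y\le v+2N$ and $(2H+K_S)R=2$, we obtain $v\ge2H^2+K_SH$.

We may now replace $S$ by a resolution. Let $b$ be the genus of $B$. On a $\PP^1$-bundle over $B$, a divisor $H$ of fibre degree two has $H^2+2KH=8(b-1)$. Blowing up a point of multiplicity $\mu\in\{0,1,2\}$ adds $2\mu-\mu^2\ge0$ to this number. Hence, by Riemann--Roch,
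\[
v\ge2\chi(S,H)+10(b-1).
\]
The divisor $H$ is relatively generated, so it has no higher direct image on $B$. Its direct image contains $f_*\omega_X$ with torsion quotient. Therefore $\chi(S,H)\ge p-h^1(f_*\omega_X)$. If $b\ge1$, then (C) gives $v\ge2p-6$. If $b=0$, the three summands of $f_*\omega_X$ have degree at least $-2$, and two of them have sections because $k=2$. So $h^1\le1$ and $v\ge2p-12$. \qed

\section{Equations of simple fibrations}\label{sec:eq}

\begin{thm}\label{weier}
Let $f\colon X\to B$ be a simple fibration and $\cE=f_*\omega_{X/B}$. Then $f$ determines
\begin{itemize}
\item a line subbundle $\cQ\subset\Sym^2\cE$, generically spanned by a quadric of rank three or four, with quotient algebra $\cS=\Sym\cE/(\cQ)$;
\item a line bundle $U$ on $B$, and maps $f_j\colon U^j\to\cS_j$ for $j=4,6,8,10$,
\end{itemize}
such that the relative canonical algebra of $f$ is
\[
\cS[y,z]/(z^2-y^5-f_4y^3-f_6y^2-f_8y-f_{10}).
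\]
Here $y$ and $z$ have degrees $2$ and $5$ and are local generators of $U^2$ and $U^5$. With $\lambda=\deg\cE$, $\varepsilon=\deg\cQ$ and $u=\deg U$, we have
\begin{equation}\label{numerics}
3u=\lambda-\varepsilon,\qquad K_{X/B}^4=\lambda+5u.
\end{equation}
The base scheme $\fB$ is a section of $f$, and $U=\omega_{X/B}|_{\fB}$.
\end{thm}

\begin{proof}
In this proof $L=K_{X/B}$.

\textbf{Step 1}: the base scheme. By Lemma \ref{baselocus}, three general elements of $\cE_b$ cut out a scheme $Z$ of length two on $X_b$. Relative vanishing, base change and duality give $H^i(X_b,-jL)=0$ for $i<3$ and $j\ge1$. By (C), $h^0(\cO_{X_b})=1$. The Koszul complex then shows that our three sections span $H^0(\mathcal I_Z(L))$. So a fourth does not vanish on $Z$, and $\fB_b$ has length at most one. Since $\fB$ dominates $B$, it is a section. Put $U=L|_{\fB}$.

\textbf{Step 2}: the quadric bundle. Three general canonical divisors of $F$ meet in at most one point besides the base point. As $F$ is not rational, its canonical map is not dominant onto $\PP^3$. Two of them meet in a moving curve of degree two, so the image is a quadric surface. The relative canonical image is therefore an integral divisor $Q\subset\PP(\cE)$ of relative degree two. Its equation defines $\cQ$. Let $H$ be the tautological class.

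Let $\mathcal I$ be the ideal of $\fB$. The surjection
\[
\bigoplus_j\cS_j\otimes U^{-j}\longrightarrow\bigoplus_j\mathcal I^j/\mathcal I^{j+1}
\]
is an isomorphism, because the source is integral and both algebras have dimension four. So at each point of $\fB$, the variety $X$ is formally isomorphic to the relative affine cone over $Q$. As $X$ is normal, so is $Q$.

Let $\hat X$ be the blow-up of $\fB$, with exceptional divisor $\Gamma$. The relative canonical map becomes a morphism $\varphi\colon\hat X\to Q$, which maps $\Gamma$ isomorphically onto $Q$, and $L=H+\Gamma$. The variety $\hat X$ is normal and Gorenstein, since $X$ and the Cartier divisor $\Gamma$ are. We have blown up a curve of hypersurface double points in a fourfold, so $K_{\hat X/B}=L+\Gamma$.

Adjunction gives $K_{Q/B}=3U-2H$. Computing in $\PP(\cE)$ gives $K_{Q/B}=\det\cE-\cQ-2H$. Hence $3u=\lambda-\varepsilon$. Moreover
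\[
L^4=LH^3+\Gamma(L^3+L^2H+LH^2)=(2\lambda-\varepsilon)+2u=\lambda+5u.
\]

\textbf{Step 3}: the Weierstrass form. The divisor $\Gamma$ is $\varphi$-ample and meets each fibre in one reduced point. So each fibre is an irreducible curve, smooth at that point. Over the smooth locus $Q^\circ$ of $Q$, the map $\varphi$ is thus flat, with integral Gorenstein fibres whose dualizing sheaf is $\cO(2\Gamma)$. These curves have genus two and Weierstrass semigroup $\langle2,5\rangle$ at $\Gamma$.

Locally on $Q^\circ$, trivialize $\cO_\Gamma(\Gamma)=U-H$. Choose functions $y$ and $z$ with poles of order $2$ and $5$ along $\Gamma$ and leading coefficient one. Completing the square in $z$ and the fifth power in $y$ puts their relation in the stated form, and it determines $y$ and $z$ uniquely. Hence they glue, and $f_j\in H^0(Q^\circ,j(H-U))$. Twisting $\varphi_*\cO(i\Gamma)$ by $iH$ shows that $\bigoplus_i\varphi_*\cO(iL)$ is free over $\bigoplus_i\cO_{Q^\circ}(iH)$, with basis the $y^a$ and $y^az$. The complements of $Q^\circ$ and of $\varphi^{-1}(Q^\circ)$ have codimension at least two. Pushing forward to $B$ finishes the proof.
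\end{proof}

\section{The slope inequality and the Noether inequality}\label{sec:slope}

By \eqref{numerics}, Theorem \ref{main5} is the first assertion of the following.

\begin{thm}\label{slope}
A simple fibration satisfies $125u\ge14\lambda$. If equality holds, $\lambda>0$ and $B=\PP^1$, then $\lambda=250m$ for an integer $m\ge1$, and $X$ has the form \eqref{extremal}.
\end{thm}

\begin{proof}
Recall that $\cE$ is nef. If the quadric has generic rank four, its discriminant gives $4\varepsilon\le2\lambda$. So $6u\ge\lambda$, which is stronger than the claim.

Let the generic rank be three. Then $\cQ\subset\Sym^2\cE'$ for a rank three subbundle $\cE'\subset\cE$. Put
\[
\nu=\deg\cE/\cE'\ge0,\qquad\kappa=\deg\cE'-\varepsilon=3u-\nu,\qquad\gamma=u-\nu.
\]
The discriminant has degree $\delta=2\deg\cE'-3\varepsilon\ge0$, and
\begin{equation}\label{lambda}
\lambda=9u-2\nu-\delta.
\end{equation}
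It suffices to prove $\gamma\le27\nu$, for then $u\le28\nu$ and $\lambda\le(9-\frac1{14})u$. We may assume $\gamma>0$.

\textbf{Step 1}: coordinates. The rest of the estimate involves only the bundles, the maps $f_j$ and the general fibre. So we may pull these back along finite covers of $B$.

At a zero of the discriminant, diagonalize the quadric as $\sum\tau^{c_i}x_i^2$, where $c_1\le c_2\le c_3$ are even after a base change. Enlarge $\cE'$ by replacing $x_i$ with $\tau^{(c_i-c_3)/2}x_i$, and saturate $\cQ$. This makes the conic smooth there, and lowers $\deg\cE'-\deg\cQ$ by $\frac12(c_1+c_2)$. A smooth conic bundle is a $\PP^1$-bundle. So after a further base change $\cE'\subseteq\Sym^2\cV$, where $\cV$ has rank two and degree at most $\kappa$, and the quadric is the Veronese relation. Enlarge $\cV$ until $\deg\cV=\kappa$.

Let $\alpha+\frac\nu2\ge\beta+\frac\nu2$ be the Harder--Narasimhan slopes of $\cV$, so that
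\begin{equation}\label{ab}
\alpha+\beta=3\gamma+\nu.
\end{equation}
Put $\cE^+=\cE+\Sym^2\cV$. This is a nef extension of $\cE/\cE'$ by $\Sym^2\cV$. Take a local frame $s,t$ of $\cV$, with $s$ spanning the destabilizing subbundle if there is one, and complete $s^2,st,t^2$ to a frame of $\cE^+$ by $w$. Then $\cS_j$ embeds in the analogous bundle $\cS_j^+$, which has local basis
\[
s^at^bw^{j-(a+b)/2},\qquad a+b\text{ even},\quad a+b\le2j.
\]
Let $P$ be the set of points $(a/j,b/j)$ such that this monomial occurs in $f_j$ on a general fibre $F$.

\textbf{Step 2}: the singularities. Set $w=1$. The Weierstrass equation defines a hypersurface $F'\subset\mathbb A^4_{s,t,y,z}$. It is a double cover of an open subset of $F$, \'etale in codimension one. So $F'$ is canonical, and $(\mathbb A^4,F')$ is plt by inversion of adjunction. We claim that
\begin{equation}\label{test}
\min_{(\xi,\eta)\in P}(\alpha_0\xi+\beta_0\eta)<1
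\end{equation}
for all rational $\alpha_0,\beta_0\ge0$ with $\alpha_0+\beta_0=3$. Otherwise the equation would have order $10$ for the monomial valuation with weights $(\alpha_0,\beta_0,2,5)$. These weights add up to $10$, so the valuation would have log discrepancy zero. This is Reid's test \cite[\S4]{R2}.

\textbf{Step 3}: the case $\beta<0$. Here $\cV$ is unstable by \eqref{ab}. The lexicographic order on $(a,b)$ filters $\cS_j^+$, and the graded pieces are line bundles of degree $j\nu+a\alpha+b\beta$. So the first monomial occurring in $f_j$ satisfies $j\gamma\le a\alpha+b\beta\le a\alpha$. By \eqref{test} with $(\alpha_0,\beta_0)=(3,0)$, for some $j$ this monomial has $a/j<\frac13$, hence $a/j\le\frac3{10}$. Thus $\alpha\ge\frac{10}3\gamma$.

The quotient $\cE^+/\langle s^2,st\rangle$ has degree $2\beta+2\nu\ge0$. So \eqref{ab} gives $3\gamma+\nu\ge\frac{10}3\gamma-\nu$, that is, $\gamma\le6\nu$.

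\textbf{Step 4}: the case $\beta\ge0$. Changes of frame now preserve the decreasing filtration of $\cS_j^+$ by the weight $a\alpha+b\beta$. The graded piece of weight $\omega$ is semistable of slope $j\nu+\omega$. Since $\deg U^j=j\nu+j\gamma$, every point of $P$ satisfies $\alpha\xi+\beta\eta\ge\gamma$.

Let $\mu$ be the minimum of $\max\{\xi,\eta\}$ on the convex hull of $P$. By \eqref{test} and the minimax theorem, $\mu<\frac13$. Lemma \ref{polygon} improves this to $\mu\le\frac{27}{82}$. Hence
\[
\gamma\le(\alpha+\beta)\mu\le\tfrac{27}{82}(3\gamma+\nu),
\]
which says that $\gamma\le27\nu$.

\textbf{Step 5}: equality. Suppose that $125u=14\lambda>0$. Then the rank is three, and \eqref{lambda} forces $\delta=0$ and $\gamma=27\nu>0$. So no bundle was enlarged in Step 1, and we are in Step 4 with $\mu=\frac{27}{82}$. Both ends of the segment in Lemma \ref{polygon} lie on the line $\alpha\xi+\beta\eta=\gamma$. As $\alpha\ge\beta$, this gives $\alpha=67\nu$ and $\beta=15\nu$.

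Return to $B=\PP^1$ and put $m=\nu$. We have found
\[
\cE'=\cO(135m)x_1\oplus\cO(83m)x_2\oplus\cO(31m)x_3,\quad\cQ=\cO(166m),\quad U=\cO(28m).
\]
The extension of $\cO(m)$ by $\cE'$ splits. For degree reasons, the quadric involves only $x_1^2$, $x_1x_2$, $x_1x_3$ and $x_2^2$, the last two with nonzero constant coefficients. A change of $x_3$ turns it into $x_1x_3-x_2^2$. Each $\cS_j$ is then a direct sum of line bundles spanned by monomials, so the $f_j$ are polynomials as in \eqref{extremal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Write $v=K_X^4$ and $p=p_g(X)$. Since $\frac1{25}(39p-244)<\frac85(p-6)$, we may assume $v<\frac85(p-6)$. By Theorem \ref{main4}, we may assume that $X$ has a simple fibration over a curve of genus $b$ and that $K_X$ is nef. Then
\[
v=K_{X/B}^4+16(b-1),\qquad p=\lambda+4(b-1)+h^1(f_*\omega_X)\le\lambda+4b.
\]
If $b\ge1$, Theorem \ref{main5} gives $25v\ge39p-156$.

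Let $b=0$. Since $K_X\fB\ge0$, we have $u\ge2$. We claim that every section $\sigma$ of the quadric bundle $Q$ has $H\sigma\ge2$. Otherwise $H\sigma<u$, so all $f_j$ vanish on $\sigma$. Then $y=z=0$ lifts $\sigma$ to a curve in $X$ of canonical degree $H\sigma-2<0$, which is impossible.

If $h^1(f_*\omega_X)>0$, then $\cE$ has a trivial quotient. By the claim, the corresponding section of $\PP(\cE)$ is not contained in $Q$, so $\varepsilon\le0$. Then \eqref{numerics} gives $v\ge\frac83\lambda-16\ge\frac83(p-6)$, a contradiction. Therefore $\lambda=p+4$, and Theorem \ref{main5} reads $v+16\ge\frac{39}{25}(p+4)$. This is \eqref{Noether}.
\end{proof}

\section{Moduli spaces of fourfolds on the Noether line}\label{sec:moduli}

This section proves Theorem \ref{main2}. Suppose that equality holds in \eqref{Noether}. By the last proof and Theorem \ref{slope}, the canonical model has a crepant model of the form \eqref{extremal}. The section $x_1=x_2=x_3=0$ of $Q$ has $H$-degree $m$, so $m\ge2$.

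\subsection{Existence}
Conversely, let $X\subset\FF_m$ be given by \eqref{extremal}, with $m\ge2$. It lies in the smooth locus of $\FF_m$, so it is Gorenstein. By adjunction $K_X$ has bidegree $(-2,1)$, so it is nef, and it is ample over $\PP^1$. If $X$ has canonical singularities, it is a simple fibration with $\lambda=250m$ and $u=28m$, and it has the stated invariants.

\begin{prop}
The tuples $(f_j)$ for which $X$ has canonical singularities form a non-empty open set.
\end{prop}

\begin{proof}
For Gorenstein singularities, being canonical is the same as being rational. So openness follows from Elkik's theorem on deformations of rational singularities \cite{El}.

Substitute $(x_1,x_2,x_3)=(s^2,st,t^2)$. The coefficient of $s^at^bw^{j-(a+b)/2}$ in $f_j$ is a form in $\tau_0,\tau_1$ of degree
\begin{equation}\label{coeff}
m(67a+15b-27j).
\end{equation}
Locally, $X$ is a finite quotient of a slice of the resulting hypersurface. So it suffices to show that this hypersurface has rational singularities for general $(f_j)$. The monomials $z^2$, $y^5$, $s^{20}$ and $t^{20}$ are allowed. By Bertini's theorem, it is therefore smooth away from $s=t=y=z=0$.

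Near that locus set $w=1$, and give $s,t,y,z$ the weights $67,15,54,135$. By \eqref{coeff}, every fibre over $\PP^1$ has an equation
\[
z^2=y^5+c\,s^3ty+c'\,t^{18}+(\text{terms of weight}>270),
\]
with nonzero constants $c,c'$. The leading part is singular exactly along the $s$-axis, with transversal type $A_1$ away from the origin. The sum of the weights is $271>270$. By the Flenner--Watanabe criterion \cite{Fl}, a normal weighted homogeneous hypersurface which is rational off the vertex, and whose degree is less than the sum of the weights, is rational at the vertex too. So the leading part has rational singularities. By \cite{El}, the same holds near our locus for each fibre, and then for the total space.
\end{proof}

\subsection{The dimension}
By Kawamata--Viehweg vanishing, the canonical models form a flat family over this open set. It maps onto the moduli space, which is therefore irreducible and unirational.

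The pencil of degree two is unique. Indeed, two distinct ones would have $L^2(F+F')^2\ge2$, where $L=K_X$, and the Hodge index theorem would give $2K_X^4\le16$. The fibration is the normalized graph of this pencil, and it determines the data of Theorem \ref{weier}. So the fibres of the moduli map are the orbits of the automorphism group of $(\PP^1,\cE,\cQ,U)$. This group has dimension
\[
3+1+(52m+3)+(246m+4)=298m+11.
\]
The four terms come from $\PP^1$, from $U$, from $(\cE',\cQ)$, and from the substitutions $w\mapsto cw+\sum h_ix_i$. As $X$ has finitely many automorphisms, each stabilizer is a finite extension of the group $\CC^*$ defining the grading.

The following table gives, for each $j$, the number of monomials with $67a+15b-27j\ge0$ and the sum of these values.
\[
\begin{array}{c|cccc|c}
j&4&6&8&10&\text{total}\\\hline
\text{number}&20&39&65&97&221\\
\text{sum}&3318&9408&20326&37476&70528
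\end{array}
\]
By \eqref{coeff}, there are $70528m+221$ parameters. Subtracting $298m+10$ leaves $70230m+211$. This completes the proof of Theorem \ref{main2}.

\section{Examples in higher even dimension}\label{sec:ex}

Proposition \ref{lower} gives $s_n\ge\frac43$. For the upper bounds we use Weierstrass-type equations arranged along a binary tree.

\subsection{The construction}
Fix coprime integers $2\le a<b$, and integers $h\ge1$ and $e\ge0$. Put $c=ab-a-b$ and $N=(2^h-1)c+e-2$, and assume $N>e$. Take the full binary tree with $2^h-1$ vertices, and the following variables:
\begin{itemize}
\item $x,w_1,\dots,w_N$ of degree $1$;
\item $y_i,z_i$ of degrees $a,b$ for each vertex $i$;
\item $y'_j,z'_j$ of degrees $2,3$ for $1\le j\le e$.
\end{itemize}
Attach a variable $m_i$ to each vertex: the root gets $x$, and the two children of $i$ get $y_i$ and $z_i$.

Let $T$ be a large multiple of $(ab)^h$. Define recursively
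\[
\wt x=T,\qquad\gamma_i=\frac{\wt m_i}{ab},\qquad\wt y_i=a\gamma_i,\qquad\wt z_i=b\gamma_i,
\]
and give the other variables weight zero. The variables $y_i,z_i$ at the leaves have total weight $\nu=\eta T$, where $\eta=\big(\frac{a+b}{ab}\big)^h$. A telescoping sum gives $c\sum\gamma_i=T-\nu$.

Let $\FF$ be the weighted projective bundle over $\PP^1\times\PP^1$ in which $x$ has class $H-(2,T)$, and any other variable $\xi$ has class $(\deg\xi)H-(0,\wt\xi)$. Define $X\subset\FF$ by
\begin{equation}\label{tree}
z_i^a-y_i^b=m_ig_i,\qquad z_j'^2-y_j'^3=g'_j(w_1,\dots,w_N).
\end{equation}
Here $g'_j$ is a general sextic form. The section $g_i$ is general of class $(ab-\deg m_i)H$, twisted by $(2,0)$ when $i$ is the root.

\begin{prop}\label{treeprop}
The variety $X$ is Gorenstein minimal of dimension $n=(2^h-1)(a-1)(b-1)+2e$, and
\[
K_X^n=4T+2n(\nu-2)+\tfrac2c(T-\nu),\qquad p_g(X)\ge3T+(N+3)(\nu-1).
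\]
\end{prop}

\begin{proof}
Let $\FF^\circ$ be the smooth open set where some variable of degree one is nonzero, or both members of some pair $(y_i,z_i)$ or $(y'_j,z'_j)$ are nonzero. Then $X\subset\FF^\circ$. To see this, suppose that $x$ and all $w_l$ vanish, and apply \eqref{tree} to a nonzero pair, chosen nearest to the root if it lies in the tree.

The degree of $g_i$ lies in both semigroups $\langle a,b\rangle$ and $\langle2,3\rangle$, and all weights are non-negative. So $g_i$ moves in a system without base points on $\FF^\circ$. Up to rescaling the variables, the equations \eqref{tree} are thus general members of linear systems on $\FF^\circ$ with base ideals
\[
\mathfrak b_i=(m_i,y_i^b,z_i^a),\qquad\mathfrak b'_j=(y_j'^3,z_j'^2)+(w_1,\dots,w_N)^6.
\]
We claim that $(\FF^\circ,\prod\mathfrak b_i\prod\mathfrak b'_j)$ is klt. For monomial ideals it is enough \cite{How} to check that
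\[
\sum_i\omega(\mathfrak b_i)+\sum_j\omega(\mathfrak b'_j)<\sum_\xi\omega(\xi)
\]
for every nonzero assignment $\omega$ of non-negative weights to the variables.

For the variables $x,y_i,z_i$, use $\omega(\mathfrak b_i)\le\omega(m_i)$ and the fact that the $m_i$ are distinct. Equality in the sum forces $\omega$ to vanish on the variables at the leaves. It then vanishes on all of $x,y_i,z_i$, by induction towards the root.

For the other variables, put $\omega_0=\min_l\omega(w_l)$. Since $\frac13+\frac12+\frac16=1$, we have $\omega(\mathfrak b'_j)\le\omega(y'_j)+\omega(z'_j)+\omega_0$. If $\omega_0>0$, the summed inequality is strict because $N>e$. If $\omega_0=0$, then all $\omega(\mathfrak b'_j)$ vanish. This proves the claim.

Now impose the equations one at a time. By Bertini's theorem on a log resolution, replacing one ideal by a general divisor of its system gives a plt pair. By adjunction, that divisor is normal, and it is klt with the remaining ideals. Hence $X$ is a klt local complete intersection of dimension $n$, so it is Gorenstein and canonical. It is connected, because its general fibre over $\PP^1\times\PP^1$ is a weighted complete intersection of positive dimension. Adjunction gives $K_X=H+(0,\nu-2)$, which is nef. The sections linear in $x$ and the $w_l$ give the bound on $p_g$.

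The $n-1$ variables $x,w_l,y_i,y'_j$ have no common zero on $X$. So $\prod(K_X-D_\xi)=0$, where $D_x=(2,T+\nu-2)$, $D_{y_i}=(0,\gamma_i+\nu-2)$, and $D_\xi=(0,\nu-2)$ otherwise. Since $K_X^{n-2}$ has degree one on the fibres, this relation yields $K_X^n=D_x^2+\sum_{\xi\ne x}D_xD_\xi$, which is the stated number.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Letting $T\to\infty$ in Proposition \ref{treeprop} gives
\[
s_n\le\frac{4+2n\eta+2(1-\eta)/c}{3+(N+3)\eta}.
\]
First take $h=1$, $e=0$ and $(a,b)=(2,n+1)$. Then $c=n-1$ and $N+3=n$, so $s_n<2$.

For large even $n$, take $h=4$ and $b=a+1$, where $a$ is maximal with $15a(a-1)\le n$. Choose $e$ so that the dimension is $n$. Then $1/c=O(1/n)$ and $\eta<16/a^4=O(1/n^2)$. Hence $s_n\le\frac43+O(1/n)$. \qed

\appendix
\section{A lemma on Newton polygons}

\begin{lem}\label{polygon}
Let $P$ be a non-empty set of points $(a/j,b/j)$, where $j\in\{4,6,8,10\}$ and $a,b\ge0$ are integers with $a+b$ even and at most $2j$. Let $\mu$ be the minimum of $\max\{\xi,\eta\}$ on the convex hull of $P$. If $\mu<\frac13$, then $\mu\le\frac{27}{82}$. In case of equality, up to exchanging the coordinates, $P$ contains $(\frac38,\frac18)$ and $(0,\frac{18}{10})$, and $(\mu,\mu)$ is an interior point of the segment joining them.
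\end{lem}

\begin{proof}
If the minimum is attained at a point of $P$, then $\mu\le\frac3{10}<\frac{27}{82}$. Otherwise it is attained where an edge crosses the diagonal. Write the ends of this edge as
\[
\tfrac1j(m,m+2r),\qquad\tfrac1{j'}(m'+2r',m'),\qquad1\le r,r'\le10.
\]
The larger coordinate of each end exceeds $\mu$, so the smaller coordinate of each is less than $\mu$. Hence $p=j-3m$ and $p'=j'-3m'$ lie between $1$ and $10$. Intersecting with the diagonal gives $1-3\mu=D/N$, where
\[
D=r'p+rp'-6rr'>0,\qquad N=r'j+rj'.
\]
We must show that $N\le82D$.

Since $p/r+p'/r'>6$, we may assume by symmetry that $p>3r$. Then $r\le3$ and $N\le130$, so only $D=1$ needs attention. In that case
\[
(6r-p)r'=rp'-1.
\]
If $r=3$, then $p=10$ and $r'\le3$. If $r=2$, then $p$ is odd, hence $p=7$, and again $r'\le3$. In both cases $N\le60$.

If $r=1$, then $p\in\{4,5,6\}$. For $p=4$ we get $r'\le4$ and $N\le50$. For $p=6$ we get $j=6$ and $N\le70$. For $p=5$ we get $j=8$, $m=1$ and $r'=p'-1\le9$. So $N=8r'+j'\le82$, with equality exactly when $j'=10$, $m'=0$ and $r'=9$.
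\end{proof}

\end{document}
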